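\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,fullpage}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\let\div\undefined
\DeclareMathOperator{\div}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\dist}{dist}
\newcommand{\eps}{\varepsilon}
\newcommand{\del}{\delta}
\newcommand{\bu}{\mathbf u}
\newcommand{\bv}{\mathbf v}
\newcommand{\bw}{\mathbf w}
\newcommand{\be}{\mathbf e}
\newcommand{\bj}{\mathbf j}
\newcommand{\JJ}{\mathbb J}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
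\newcommand{\cU}{\mathcal U}
\newcommand{\sA}{\mathsf A}
\newcommand{\sC}{\mathsf C}
\newcommand{\sE}{\mathsf E}
\newcommand{\sJ}{\mathsf J}
\newcommand{\sK}{\mathsf K}
\newcommand{\sR}{\mathsf R}
\newcommand{\oo}{\mathfrak o}
\newcommand{\dN}{\partial_{\cN}}
\newcommand{\Pb}{\Psi_{\mathrm b}}
\newcommand{\Pd}{\Psi_{\mathrm d}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\br}[1]{\langle #1\rangle}

\title[Almost Global Existence for SWE on the Sphere]{Almost Global Existence for the\\ Shallow Water Equations on a Rapidly Rotating Sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{shallow water equations, rotating sphere, singular limit, ill-prepared data, almost global existence, Hough modes, small divisors}
\subjclass[2020]{35B25, 35L45, 35Q31, 35Q86, 37K55, 58J45, 76U05}

\begin{document}

\begin{abstract}
For almost every value of the ratio of the Froude number to the Rossby number, sufficiently smooth solutions of the inviscid shallow water equations on a rapidly rotating sphere are shown to exist, with uniform bounds, for a time longer than any prescribed power of the inverse Rossby number. The initial data may be large and ill prepared, and their vorticity is unrestricted. Throughout that time the solution is the sum of a stationary zonal flow, Hough waves of constant amplitude, and an error of the order of the Rossby number. The proof includes showing that the frequencies of Laplace's tidal equations are non-resonant to all orders.
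\end{abstract}

\maketitle

\section{Introduction}

In this paper we prove almost global existence for the inviscid shallow water equations on a rapidly rotating sphere, and determine the behavior of solutions with general initial data, when the Froude number $\del$ and the Rossby number $\eps$ tend to zero with a fixed ratio. Cheng and Schochet \cite{CS} recently bounded the solutions uniformly on a time interval of order one, whose length depends on the size of the data, and showed that well-prepared solutions converge to stationary zonal flows. They left the ill-prepared case open, pointing out that a concrete result calls for the spectral decomposition of the large operator. We show that for almost every ratio $\del/\eps$, and for every $N$, all sufficiently smooth solutions remain bounded up to time $\del^{-N}$. Up to that time neither the zonal part of the flow nor the amplitude of any wave changes by more than $O(\del)$. In particular, no shock forms and the waves transfer no appreciable energy to zonal jets.

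Uniform bounds for related problems with variable-coefficient large terms were obtained in \cite{CM,TM} for incompressible flow and in \cite{DMS} for the equatorial beta-plane. The ill-prepared limit on the beta-plane was found by Gallagher and Saint-Raymond \cite{GSR} using the filtering method of \cite{Sch}. The frequencies there solve Matsuno's explicit cubic \cite{Mat}, and the Kelvin waves remain resonant. For a constant Coriolis parameter, rotation is known to prolong the life of sub-critical periodic solutions by a logarithmic factor \cite{CT}, and small solutions with zero relative vorticity in the whole plane are global \cite{CX}, although shocks can form \cite{ChX}. We know of no earlier almost global existence theorem for compressible flow with vorticity on a compact manifold.

Such theorems are known for Klein--Gordon equations on Zoll manifolds \cite{BDGS}, for their quasilinear perturbations on spheres \cite{De}, and for one-dimensional capillary-gravity waves \cite{BD}. For semilinear equations they hold on any compact manifold \cite{BBGI}, under a weak non-resonance condition like the one used here and with a similar loss of derivatives. For rotating fluids, the stability of forced quasi-periodic waves of the incompressible beta-plane equation was proven in \cite{FFM}.

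Two difficulties are specific to the present problem. First, the frequencies are those of Laplace's tidal equations \cite{Ho,LH}, which have no closed form, and only one parameter is available. We prove that they are linearly independent by locating the primes in the denominators of their Taylor coefficients and combining that information with analytic continuation. Second, the system is quasilinear and its Rossby frequencies accumulate at zero, so that short Rossby waves are sheared by the zonal flow rather than averaged out. Following the general plan of \cite{Bo}, we construct an accurate almost periodic approximate solution. We then extend the commuting-operator method of \cite{DMS,CS} from the state of rest to that approximate solution, which shows that errors grow only polynomially. This step uses the averaging of pseudodifferential operators from \cite{We,CdV,BGMR}, reversibility as in \cite{BD}, and a conserved quadratic form modeled on the pseudomomentum of \cite{She}.

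The theorems are stated in Section~\ref{sec:results}. The spectrum of the large operator is described in Section~\ref{sec:spec} and shown to be non-resonant in Section~\ref{sec:nr}. The commuting operators are constructed in Section~\ref{sec:nf}, and the estimates are carried out in Section~\ref{sec:unif}. An appendix collects the facts about pseudodifferential operators that are needed.

\section{Equations and Theorems}\label{sec:results}

Let $\phi$ be the longitude, $\theta$ the co-latitude and $z=\cos\theta$ the height on the unit sphere. For a vector $\bu$ tangent at $x$ put $\bu^\perp=x\times\bu$. The equations are
\begin{equation}\label{eq:swe}
\partial_t\bu+\nabla_{\bu}\bu=-\tfrac1\del\nabla h-\tfrac z\eps\bu^\perp,\qquad
\partial_th+\div(h\bu)=-\tfrac1\del\div\bu .
\end{equation}
The opposite sign of the Coriolis term, used in \cite{CS}, is obtained by the reflection $\phi\mapsto-\phi$. With $U=(\bu,h)$ and $\mu=\del/\eps$, the system is $\partial_tU=\frac1\del LU+\mathcal Q(U)$, where
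\[
LU=(-\mu z\bu^\perp-\nabla h,\,-\div\bu),\qquad \mathcal Q(U)=-(\nabla_\bu\bu,\,\div(h\bu)).
\]
We write $\ip{\cdot}{\cdot}$ for the Hermitian $L^2$ inner product, $\|\cdot\|_s$ for the $H^s$ norm, and $\partial_\phi$ for the generator of rotations about the axis. The operator $L$ is antisymmetric for real $\mu$.

\medskip
\paragraph{Hough modes}
Let $\lambda_n=n(n+1)$. Let $\JJ$ consist of $(0,0,0)$ and the integer triples $j=(\sigma,n,m)$ with $\sigma\in\{0,\pm1\}$ and $n\ge\max(|m|,1)$, and put $\br j=1+n$. By Lemma~\ref{lem:spec} below there is an orthonormal basis $(\Theta_j)_{j\in\JJ}$ with
\[
L\Theta_j=-i\omega_j(\mu)\Theta_j,\qquad \partial_\phi\Theta_j=im\Theta_j,
\]
where $\omega_j$ is real analytic and $\omega_j(0)=\sigma\sqrt{\lambda_n}$. The modes with $\sigma=\pm1$ are gravity waves and those with $\sigma=0\neq m$ are Rossby waves. The remaining modes, indexed by $\JJ_0=\{\sigma=m=0\}$, have frequency zero and are the geostrophic zonal flows. Let $\mathbb P$ be the orthogonal projection onto their span.

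Since $\omega_{\bar\jmath}=-\omega_j$ for $\bar\jmath=(-\sigma,n,-m)$, all the waves are represented by
\[
\JJ_+=\{m\ge1\}\cup\{m=0,\ \sigma=1\}.
\]
For a finitely supported $k\in\mathbb Z^{\JJ_+}$ let $k\cdot\omega=\sum k_j\omega_j$, $|k|=\sum|k_j|$ and $\br k=\max\{\br j:k_j\ne0\}$.

\begin{theorem}[Almost Global Existence]\label{thm:main}
There is a set $\mathcal M\subset(0,\infty)$, whose complement has measure zero, with the following property. For any $\mu\in\mathcal M$ and any positive integers $N$ and $s$ there is an integer $S$ such that for every $K$ there are positive $\del_0$ and $B$ for which, if
\[
\del=\mu\eps\le\del_0\qquad\text{and}\qquad\|U_0\|_S\le K,
\]
then the solution of \eqref{eq:swe} with initial data $U_0$ belongs to $C^0([-\del^{-N},\del^{-N}];H^S)$ and
\[
\max_{|t|\le\del^{-N}}\|U(t)\|_s\le B .
\]
\end{theorem}

\begin{theorem}[Convergence for Ill-Prepared Data]\label{thm:conv}
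The constants in Theorem~\ref{thm:main} can be chosen so that there are real numbers $\Omega_j$, depending on $U_0$ and $\del$ and vanishing for $j\in\JJ_0$, such that
\begin{equation}\label{eq:asym}
\Big\|U(t)-\sum_{j\in\JJ}\ip{U_0}{\Theta_j}e^{-i\Omega_jt/\del}\,\Theta_j\Big\|_s\le B\del\qquad\text{for }|t|\le\del^{-N}.
\end{equation}
In particular $\|\mathbb PU(t)-\mathbb PU_0\|_s\le B\del$. Moreover, the numbers $\Gamma_j=i\ip{\mathcal Q'(\mathbb PU_0)\Theta_j}{\Theta_j}$ are real, and the filtered solution satisfies
\begin{equation}\label{eq:profile}
\Big\|e^{-tL/\del}U(t)-\sum_{j\in\JJ}\ip{U_0}{\Theta_j}e^{-i\Gamma_jt}\,\Theta_j\Big\|_s\le B\del(1+|t|)\qquad\text{for }|t|\le\del^{-N}.
\end{equation}
\end{theorem}

\begin{theorem}[Non-Resonance]\label{thm:nr}
\textup{(i)} The functions $1$ and $\omega_j(\mu)$, $j\in\JJ_+$, are linearly independent over $\mathbb Q$.

\textup{(ii)} For almost every $\mu>0$ and for every $d$ there are $\gamma,\tau>0$ such that
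\begin{equation}\label{eq:dioph}
\dist(k\cdot\omega(\mu),\mathbb Z)\ge\gamma\br k^{-\tau}\qquad\text{whenever }0<|k|\le d .
\end{equation}
\end{theorem}

\begin{remark}
\begin{enumerate}
\item The set $\mathcal M$ is the set on which (ii) holds. For fixed $C^\infty$ data the lifespan therefore exceeds every power of $1/\eps$ as $\eps\to0$.
\item After rescaling, Theorem~\ref{thm:main} says that on a sphere with fixed rotation rate all smooth perturbations of rest of size $\del$ persist up to time $\del^{-N}$. The standard energy estimate gives $\del^{-1}$.
\item By \eqref{eq:profile} the limit equation for ill-prepared data is linear: the only effect of the nonlinearity is a shift of each frequency by the zonal flow.
\item The regularity $S$ depends on $N$, and the proof gives no explicit value for it. Nothing is asserted for $\mu\notin\mathcal M$, nor for the three-scale regime $\mu\to0$ of \cite{CS}.
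\end{enumerate}
\end{remark}

\section{The Large Operator and Its Spectrum}\label{sec:spec}

\paragraph{A cubic identity}
Let $\be$ be the vector field that generates the rotations, so that $\nabla z=\be^\perp$. Put $\curl\bu=-\div\bu^\perp$ and $\Delta\bu=\nabla\div\bu+\nabla^\perp\curl\bu$, and define
\[
\Pi U=\curl\bu-\mu zh,\qquad \cS U=(h\be,\,\bu\cdot\be),\qquad M=-\Delta+\mu^2z^2-2\mu\cS .
\]
Up to a constant and the sign convention, $M$ is the commuting operator discovered in \cite{CS}. The next lemma shows that it determines the frequencies through an exact analogue of Matsuno's cubic; compare also \cite{MO}.

\begin{lemma}\label{lem:cubic}
With $\Pi^*f=(-\nabla^\perp f,-\mu zf)$,
\begin{equation}\label{eq:cubicop}
M+L^2=\Pi^*\Pi-\mu\cS,\qquad (M+L^2)L=L(M+L^2)=\mu\partial_\phi .
\end{equation}
Hence a joint eigenvector of $iL$, $M$ and $-i\partial_\phi$ with eigenvalues $\omega$, $\Lambda$ and $m$ satisfies
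\begin{equation}\label{eq:cubic}
\omega^3-\Lambda\omega-\mu m=0 .
\end{equation}
\end{lemma}

\begin{proof}
The first identity follows by adding
\begin{align*}
-L^2U&=(\mu^2z^2\bu-\mu z\nabla^\perp h-\nabla\div\bu,\ -\Delta h+\mu z\curl\bu-\mu\bu\cdot\be),\\
\Pi^*\Pi U&=(-\nabla^\perp\curl\bu+\mu z\nabla^\perp h-\mu h\be,\ -\mu z\curl\bu+\mu^2z^2h).
\end{align*}
With $v=\bu\cdot\nabla z$ we have $\Pi LU=-\mu v$ and $\cS LU=(-\be\div\bu,\ \mu zv-\partial_\phi h)$. Thus
\[
(\Pi^*\Pi-\mu\cS)LU=\mu(\nabla^\perp v+\be\div\bu,\ \partial_\phi h).
\]
This equals $\mu\partial_\phi U$, because $[\be,\bu]=\nabla^\perp(\bu\cdot\be^\perp)+\be\div\bu$ by Cartan's formula. Taking adjoints for real $\mu$ gives the product in the other order. All the identities are polynomial in $\mu$, so they hold for complex $\mu$ as well.
\end{proof}

\paragraph{Spectrum}
The subspace on which $\partial_\phi=im$ will be called sector $m$.

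\begin{lemma}\label{lem:spec}
There are real-analytic functions $\omega_j$ on $\mathbb R$ such that for each real $\mu$ there is an orthonormal basis $(\Theta_j)$ of joint eigenvectors of $iL$, $M$, $-i\partial_\phi$ with eigenvalues $\omega_j,\Lambda_j,m$. Near $\mu=0$ we have $\omega_j=\sigma\sqrt{\lambda_n}+O(\mu)$ if $\sigma\ne0$, and $\omega_j=-\mu m/\lambda_n+O(\mu^2)$ if $\sigma=0\ne m$, while $\omega_j\equiv0$ on $\JJ_0$. Moreover, there are absolute constants $c_0,C>0$ such that:
\begin{enumerate}
\item[(a)] $\omega_j$ is holomorphic in the disc $(1+|\mu|)^2<c_0n$, and there
\[
|\Lambda_j-\lambda_n|+n\,|\omega_j-\sigma\sqrt{\lambda_n}|\le C(1+|\mu|)^2 .
\]
\item[(b)] If $(1+R)^2\le c_0n_0$, then the $\omega_j$ in sector $m$ with $n<n_0$ are the roots of a monic polynomial whose coefficients are holomorphic in $|\mu|<R$. All its roots are bounded there by $Cn_0$.
\end{enumerate}
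\end{lemma}

\begin{proof}
In sector $m$ the operator $-\Delta$ has the eigenvalues $\lambda_n$, $n\ge\max(|m|,1)$, each of multiplicity three, and the simple eigenvalue $0$ if $m=0$. Also $\|M+\Delta\|\le(1+|\mu|)^2$. So for small $c_0$ the Riesz projection of $M$ for the circle $|\Lambda-\lambda_n|=n$ is holomorphic and of rank three in the disc in (a), and the eigenvalues inside that circle are within $(1+|\mu|)^2$ of $\lambda_n$. Its range is invariant under $L$. By \eqref{eq:cubic} and $|m|\le n$, the eigenvalues of $iL$ on that range lie within $C(1+|\mu|)^2/n$ of $0$ or $\pm\sqrt{\lambda_n}$. These three discs are disjoint and each contains one eigenvalue when $\mu=0$, hence for all the $\mu$ considered. This proves (a).

The same argument applies to every $n\ge1$ when $\mu$ is small. It defines the germ of $\omega_j$ at zero, and \eqref{eq:cubic} gives the stated expansions. The one-dimensional block $n=m=0$ is invariant under complex conjugation, so its frequency is zero. For (b), take the characteristic polynomial of $iL$ on the range of the Riesz projection for the circle $|\Lambda|=n_0^2$, and bound its roots by \eqref{eq:cubic}. For real $\mu$ these blocks are Hermitian and together span $L^2$, so by Rellich's theorem \cite[\S II.6]{Ka} the germs continue analytically along the real axis.
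\end{proof}

By \eqref{eq:cubic} and continuity in $\mu$,
\begin{equation}\label{eq:west}
-m/\omega_j=(\Lambda_j-\omega_j^2)/\mu>0\qquad\text{if }\sigma=0\ne m\text{ and }\mu>0 .
\end{equation}

\paragraph{Reversibility}
In components, let $(\cI U)(\phi,\theta)=(u_\phi,-u_\theta,h)(-\phi,\theta)$. This unitary involution commutes with $M$ and anticommutes with $L$, $\mathcal Q$ and $\partial_\phi$. Together with the rotations it generates an action of $O(2)$. If $LU=0$ and $\mu\neq0$ then $\partial_\phi U=0$ and $\bu\cdot\nabla z=0$ by Lemma~\ref{lem:cubic} and its proof, so $\cI U=U$. For $\mu\in\mathcal M$ the frequencies with $j\notin\JJ_0$ are nonzero and distinct. We can therefore normalize the basis so that
\[
\cI\Theta_j=\overline{\Theta_j}=\Theta_{\bar\jmath}\qquad\text{for all }j\in\JJ .
\]

\section{Non-Resonance}\label{sec:nr}

\paragraph{Hough's recurrence}
Fix $j=(\sigma,n,m)\in\JJ_+$. Write $\bu=\nabla\chi+\nabla^\perp\psi$ and expand $\chi$ and $\psi$ in the spherical harmonics $Y_l^m$, $l\ge l_0=\max(m,1)$. Take the divergence and curl of the eigenvalue equation and eliminate $h$. With $Z=-\div z\nabla$ this yields the classical system \cite{Ho,LH}
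\[
(\omega\lambda_l+\mu m-\lambda_l^2/\omega)\chi_l=i\mu(Z\psi)_l,\qquad(\omega\lambda_l+\mu m)\psi_l=-i\mu(Z\chi)_l .
\]
The symmetric operator $Z$ couples only adjacent degrees, and
\[
Z_{l-1,l}=\tfrac12(\lambda_l+\lambda_{l-1}-2)\ip{zY_{l-1}^m}{Y_l^m}=(l^2-1)\sqrt{\tfrac{l^2-m^2}{4l^2-1}} .
\]
The system thus splits into two chains, in which $\chi$-sites and $\psi$-sites alternate. We take the chain containing $\chi_n$ if $\sigma\ne0$, and the one containing $\psi_n$ if $\sigma=0$. Multiply the $\chi$-equations by $\omega/\lambda_l$ and the $\psi$-equations by $1/(\omega\lambda_l)$. The resulting tridiagonal matrix has diagonal entries
\[
d_l=\omega^2\Big(1+\frac{\mu m}{\omega\lambda_l}\Big)-\lambda_l\quad\text{at $\chi$-sites},\qquad d_l=1+\frac{\mu m}{\omega\lambda_l}\quad\text{at $\psi$-sites},
\]
and the product of the two entries linking the sites $l-1$ and $l$ is
\[
b_l=\mu^2\,\frac{(l^2-1)(l^2-m^2)}{l^2(4l^2-1)} .
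\]

Put $w=\sigma\sqrt{\lambda_n}$. As the unknown we use $x=\omega$, with $x_0=w$, if $\sigma\neq0$, and $x=-\mu m/\omega$, with $x_0=\lambda_n$, if $\sigma=0$. In both cases $d_l$ is a power series in $(\mu,x-x_0)$. Let $f_l=\lambda_n-\lambda_l$ and $\epsilon_l=-1$ if $l-n$ is even, and $f_l=\epsilon_l=1$ if $l-n$ is odd. At $(\mu,x)=(0,x_0)$,
\begin{equation}\label{eq:d0}
d_l=f_l,\quad\partial_xd_n=2w\quad(\sigma\ne0);\qquad\quad d_l=-\lambda_l^{\epsilon_l}f_l,\quad\partial_xd_n=-1/\lambda_n\quad(\sigma=0).
\end{equation}
The Neumann series for the Riesz projection shows that each Taylor coefficient of the eigenvector at $\mu=0$ involves only finitely many degrees $l$. Eliminating the sites $l\ne n$ therefore shows that the Taylor series of $x$ is the unique formal solution, with $x(0)=x_0$, of
\begin{equation}\label{eq:cf}
d_n=\cfrac{b_{n+1}}{d_{n+1}-\cfrac{b_{n+2}}{d_{n+2}-\cdots}}+\cfrac{b_n}{d_{n-1}-\cfrac{b_{n-1}}{d_{n-2}-\cdots}}\,,
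\end{equation}
where the second fraction stops at $d_{l_0}$. Cutting the first fraction after $d_l$ changes $x$ by $O(\mu^{2(l+1-n)})$.

Let $\mathcal R$ be the ring obtained from $\mathbb Q[\nu,m,w]/(w^2-\nu(\nu+1))$ by inverting all polynomials in $\nu$ that have no positive integer zero.

\begin{lemma}\label{lem:rat}
For each $\sigma$ and $i$ there is an element of $\mathcal R$ whose value at $\nu=n$, $m$, $w=\sigma\sqrt{\lambda_n}$ is the $i$th Taylor coefficient of $\omega_{(\sigma,n,m)}$ at $\mu=0$, for all $(\sigma,n,m)\in\JJ_+$. For $\sigma=0$ it does not involve $w$.
\end{lemma}

\begin{proof}
In \eqref{eq:cf} replace $n$ by an indeterminate $\nu$, let $l$ range over $\nu+\mathbb Z$, and make both fractions infinite. The solution has coefficients in $\mathbb Q(\nu)[m,w]$. Fix an integer $n\ge1$ and put $e=\nu-n$. It suffices to show that this equation has no pole at $e=0$ and reduces there to \eqref{eq:cf}.

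For integers $l\ne n$ we have $f_l\ne0$, since $-1-n$ and $n$ have opposite parity. So only the sites $e$ and $e-1$, where $\lambda_l$ vanishes with $e$, can cause a singularity. They enter through
\begin{equation}\label{eq:sigma}
\frac{b_{e+1}(d_{e-1}-b_{e-1}G)}{d_ed_{e-1}-b_e-d_eb_{e-1}G}\,,
\end{equation}
where $G=1/(d_{e-2}-\cdots)$ is regular. The poles of $d_e$ and $d_{e-1}$ are simple and $b_{e\pm1}$ are divisible by $e$, so only $d_ed_{e-1}-b_e$ needs to be examined. If $\lambda$ and $\lambda'$ are the values of $\lambda_l$ at the $\chi$-site and the $\psi$-site of this pair, then
\[
d_ed_{e-1}-b_e=\omega^2+\frac{2\omega\mu m}{e^2-1}-\lambda-\frac{\mu m}\omega\frac{\lambda}{\lambda'}+\Big(\frac{\mu^2m^2}{e^2(e^2-1)}-b_e\Big).
\]
The last bracket is even in $e$ and its double poles cancel. Also $\lambda/\lambda'\to-1$ as $e\to0$. So the expression is regular, and it equals $\pm\lambda_n\ne0$ at $e=\mu=0$, $x=x_0$. Hence \eqref{eq:sigma} is regular.

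At $e=0$ the second fraction stops at $d_{l_0}$, as required. For $m\ge2$ this is because $b_m=0$. For $m=1$, and for $m=0$ with $\sigma\ne0$, it is because the numerator of \eqref{eq:sigma} vanishes.
\end{proof}

\paragraph{Primes in the denominators}
Let $p$ be a large prime and $\oo$ the ring of integers of the unramified quadratic extension of $\mathbb Q_p$. We embed the finitely many square roots $\sqrt{\lambda_n}$ under consideration into $\oo$. Define
\[
\varrho_m(n)=\prod_{i=1}^m\frac{n+1-i}{n+i}\,.
\]

\begin{lemma}\label{lem:padic}
Let $j=(\sigma,n,m)\in\JJ_+$ and $\omega_j=\sum c_i\mu^i$. Let $p$ be sufficiently large, and put $\kappa=\frac{p-1}2-n$. Then $pc_i\in\oo$ for $i<4\kappa$. The numbers $p^3c_{4\kappa}$ and $p^3c_{4\kappa+1}$ lie in $\oo$, and modulo $p$
\[
p^3(c_{4\kappa}+\mu c_{4\kappa+1})\equiv u\,\varrho_m(n)^2\times
\begin{cases}\dfrac1{2w}-\dfrac{\mu m(4n+1)}{2\lambda_n^2}&\text{if }\sigma\ne0,\\[10pt]\dfrac{\mu m}{(n+1)^4}&\text{if }\sigma=0,\end{cases}
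\]
where the unit $u\in\oo$ depends only on $n$ and $p$.
\end{lemma}

\begin{proof}
Put $\ell=\frac{p-1}2$ and cut the chain to $l_0\le l\le p-1-l_0$. This changes $x$ only by $O(\mu^{4\kappa+2})$. We work in the ring $\mathfrak A=\oo[[\mu,x-x_0]]$. By \eqref{eq:d0}, all the $d_l$ in this range are units of $\mathfrak A$ except $d_n$ and $d_{p-1-n}$. All the $b_l$ lie in $\mathfrak A$ except $b_\ell$ and $b_{\ell+1}$, for which $pb_\ell\equiv-pb_{\ell+1}$ modulo $p$. The reflection $l\mapsto p-1-l$ preserves the parity of $l$, and it preserves the $d_l$ and the other $b_l$ modulo $p$.

Let $G_-$ be the diagonal entry at $\ell-1$ of the inverse of the chain $l<\ell$, and $G_+$ the diagonal entry at $\ell+1$ of the inverse of the chain $l>\ell$. After clearing denominators, the vanishing of the determinant of the whole chain is the equation
\[
d_\ell=b_\ell G_-+b_{\ell+1}G_+ .
\]
Taking the Schur complement at the site $n$ gives
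\[
G_-=\text{(an element of $\mathfrak A$)}+\frac{b_{n+1}\cdots b_{\ell-1}}{\big((d_{n+1}\cdots d_{\ell-1})^2+O(\mu^2)\big)\big(d_n+O(\mu^2)\big)}\,,
\]
where $O(\mu^2)$ means a member of $\mu^2\mathfrak A$. The reflected formula holds for $G_+$. Since $\partial_xd_n$ is a unit, Weierstrass division yields
\[
pb_\ell G_-=\mu^2g_-+\frac{\beta_-}{x-x_-},\qquad-pb_{\ell+1}G_+=\mu^2g_++\frac{\beta_+}{x-x_+},
\]
with $g_\pm\in\mathfrak A$, $x_\pm\in\oo[[\mu]]$, $x_-(0)=x_0$ and $\beta_\pm\in\mu^{2\kappa}\oo[[\mu]]$. By the reflection symmetry, the objects with subscripts $+$ and $-$ agree modulo $p$. Write $x_+-x_-=p\alpha$, $\beta_+-\beta_-=p\beta'$ and $y=x-x_-$. The series $\tilde d=d_\ell-\mu^2(g_--g_+)/p$ is a unit of $\mathfrak A$, and the equation becomes
\[
p\alpha y=y^2+(\alpha\beta_-+\beta'y)/\tilde d .
\]
We will see that $\alpha$ is a unit. Let $\vartheta\in\mu^{2\kappa}\oo[[\mu]]$ be the value of $\beta_-/\tilde d$ at $x=x_-$. Since $y(0)=0$, two iterations of the equation give
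\begin{equation}\label{eq:y}
y=\frac\vartheta p+\frac{\vartheta^2}{p^3\alpha}+p^{-2}\mu^{4\kappa}y_1+O(\mu^{6\kappa}),\qquad y_1\in\oo[[\mu]].
\end{equation}

It remains to compute $\alpha$ and $\mu^{-2\kappa}\vartheta$ modulo $p$, to first order in $\mu$ if $\sigma\ne0$ and at $\mu=0$ if $\sigma=0$. Define the units $B_m=p\mu^{-2\kappa}b_{n+1}\cdots b_\ell$ and $f=(f_{n+1}\cdots f_{\ell-1})^2f_\ell$. Up to $O(\mu^2)$, the series $x_-$ and $x_+$ are the zeros of $d_n$ and $d_{p-1-n}$, and
\[
\mu^{-2\kappa}\vartheta=\frac{B_m}{(d_{n+1}\cdots d_{\ell-1})^2\,d_\ell\,\partial_xd_n}\bigg|_{x=x_-}.
\]
We use repeatedly that $\ell\equiv-\frac12$ and $\lambda_{p-1-n}-\lambda_n=p(p-1-2n)$.

Suppose $\sigma\ne0$. Up to $O(\mu^2)$ we have $x_-=w-\mu m/(2\lambda_n)$, and at that point $\partial_xd_n=2w$ and $d_l=f_l\big(1+\frac{\mu m}{w\lambda_l}\big)$ for both parities of $l$. Moreover
\[
2\sum_{l=n+1}^{\ell-1}\frac1{\lambda_l}+\frac1{\lambda_\ell}=\frac2{n+1}-\frac2\ell+\frac1{\ell(\ell+1)}\equiv\frac2{n+1}\,.
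\]
Hence, modulo $(p,\mu^2)$,
\[
\mu^{-2\kappa}\vartheta\equiv\frac{B_m}{2wf}\Big(1-\frac{2\mu m}{w(n+1)}\Big),\qquad\alpha\equiv-\frac{2n+1}{2w}\Big(1+\frac{\mu m}{w\lambda_n}\Big).
\]
Suppose $\sigma=0$. The product $\prod_{l=n+1}^{l'}\lambda_l^{\epsilon_l}$ telescopes to $(n+1)(l'+1)^{\epsilon_{l'}}$, and $(\ell+1)/\ell\equiv-1$. So by \eqref{eq:d0}, modulo $(p,\mu)$,
\[
\mu^{-2\kappa}\vartheta\equiv-\frac{B_m\lambda_n}{f(n+1)^2}\,,\qquad\alpha\equiv-(2n+1).
\]
In this case $\omega=-\mu m/x=-\mu m/x_-+\mu my/x_-^2+O(\mu y^2)$, and the last term contributes at most $p^2$ to the denominators through order $4\kappa+1$.

Finally,
\[
\frac{B_m}{B_{m-1}}=\frac{(n+1-m)(\ell+m)}{(n+m)(\ell+1-m)}\equiv-\frac{n+1-m}{n+m}\,,
\]
so $B_m^2\equiv B_0^2\varrho_m(n)^2$. Substituting these values into \eqref{eq:y} proves the lemma with $u=-B_0^2/((2n+1)f^2)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nr}\,\textup{(i)}]
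Call $k\ne0$ a relation if $k\cdot\omega$ is constant. Its top level is the largest $n$ occurring in its support. Its top row consists of the numbers $k_m^\sigma=k_{(\sigma,n,m)}$ at that level, with $k_0^-=k_0^0=0$.

Apply Lemma~\ref{lem:padic} with the $\kappa$ of the top level. Lower levels have larger $\kappa$, so they contribute nothing modulo $p$. The resulting congruences hold for all large $p$, and are therefore equalities:
\begin{equation}\label{eq:top}
\sum_m(k_m^+-k_m^-)\varrho_m(n)^2=0,\qquad
\sum_mm\Big[\frac{n^2k_m^0}{(n+1)^2}-\frac{4n+1}2(k_m^++k_m^-)\Big]\varrho_m(n)^2=0 .
\end{equation}

We claim that a given nonzero row satisfies \eqref{eq:top} for only finitely many $n$. Otherwise \eqref{eq:top} holds identically in $n$. For $m\ge1$ the function $\varrho_m^2$ has a double pole at $n=-m$, where the $\varrho_{m'}$ with $m'<m$ are regular. So the first identity gives $k_m^+=k_m^-$ for all $m$, and in particular $k_0^+=0$. Let $m\ge1$ be the largest index with $(k_m^0,k_m^+)\ne0$. If $m=1$, the bracket in \eqref{eq:top} must vanish identically, which is impossible. If $m\ge2$, it must have a double zero at $n=-m$. That forces $-m$ to be a critical point of $n^2/((4n+1)(n+1)^2)$. But the nonzero critical points satisfy $4n+1=2n(n+1)$, which has no integer solution. This proves the claim.

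Now suppose that $k$ is a relation. By Lemma~\ref{lem:spec}(b), it can be continued analytically along any loop in a disc $|\mu|<R$ that is based near zero and avoids a discrete set. Continuation permutes the distinct germs in each sector. In sector $0$ the nonzero germs are $\pm\omega_{(1,n,0)}$. So we obtain a new relation, whose coefficients are those of $k$, up to sign, attached to modes with the same values of $m$. Only finitely many top rows can arise in this way. By the claim, the top levels of all these relations are bounded.

Consequently, if $k_j\ne0$ then the germ $\omega_j$ has only finitely many continuations. Their elementary symmetric functions are single valued, and by Lemma~\ref{lem:spec}(b) they are $O(R^C)$ in $|\mu|<R$. They are therefore polynomials, and $\omega_j$ is an algebraic function. By Eisenstein's theorem \cite{DvP}, an algebraic power series with coefficients in a number field has only finitely many primes in its denominators. Since $\varrho_m(n)\ne0$ for $m\le n$, this contradicts Lemma~\ref{lem:padic}.
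\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nr}\,\textup{(ii)}]
Fix $R$ and $d$. Lemma~\ref{lem:spec}(a) and Cauchy's estimates, on discs of radius $1$ and of radius comparable to $\sqrt n$, give
\begin{equation}\label{eq:der}
|\omega_j^{(i)}(\mu)|\le C_i\min(n^{-1},n^{-i/2})\qquad\text{for }i\ge1,\ \mu\in[0,R],\ j\in\JJ_+ .
\end{equation}
We claim that for some integer $D$,
\begin{equation}\label{eq:trans}
\max_{1\le i\le D}|(k\cdot\omega)^{(i)}(\mu)|\ge D^{-1}\br k^{-D}\qquad\text{for }0<|k|\le d,\ \mu\in[0,R].
\end{equation}
If not, choose a counterexample $(k_D,\mu_D)$ for each $D$. Along a subsequence, $\mu_D\to\mu_*$ and $k_D\cdot\omega=\sum_qc_q\omega_{j_q}$, with fixed nonzero integers $c_q$, fixed $\sigma_q$, distinct $j_q$, and $n_1\le n_2\le\cdots$. We may also assume that each $j_q$ either is constant or has $n_q\to\infty$.

If $j_1$ is constant, then by \eqref{eq:der} the sum over the constant $j_q$ has all its derivatives zero at $\mu_*$. This contradicts (i).

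Otherwise we may assume that each ratio $\log n_q/\log n_1$ converges in $[1,\infty]$. Let $g$ be the sum of the terms for which the limit is finite. By \eqref{eq:der} and the choice of $k_D$, each derivative $g^{(i)}(\mu_D)$, $i\ge1$, tends to zero faster than every power of $1/n_1$. By Taylor's formula and the bound $C_in_1^{-i/2}$ in \eqref{eq:der}, so does each $g^{(i)}(0)$. By Lemma~\ref{lem:rat}, multiplying $g^{(i)}(0)$ by a nonzero integer of size $n_1^{O(1)}$ produces an algebraic integer of degree at most $2^d$, all of whose conjugates have size $n_1^{O(1)}$. Its norm is an integer that tends to zero. So for each $i$ we have $g^{(i)}(0)=0$ once $D$ is large.

The numbers $g^{(i)}(0)$, $i\ge1$, are the values of fixed elements of a finite tensor power of $\mathcal R$. That ring is Noetherian, so finitely many of these elements generate an ideal containing all of them. Hence for large $D$ all the $g^{(i)}(0)$ vanish simultaneously, again contradicting (i). This proves \eqref{eq:trans}.

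By \eqref{eq:der} and \eqref{eq:trans}, $[0,R]$ splits into $O(\br k^D)$ intervals, on each of which one derivative of $k\cdot\omega$ of order between $1$ and $D$ is at least $\frac1{2D}\br k^{-D}$ in absolute value. If $|g^{(i)}|\ge\beta$ on an interval, then $|g|\le\eta$ on a subset of measure at most $C_i(\eta/\beta)^{1/i}$. The range of $k\cdot\omega$ on $[0,R]$ has bounded length. So the set where $\dist(k\cdot\omega,\mathbb Z)<\gamma\br k^{-\tau}$ has measure at most $C\gamma^{1/D}\br k^{D+1-\tau/D}$, for $\gamma\le1$ and $\tau\ge D$. There are $O(n^{2d})$ vectors $k$ with $\br k\le n$. For large $\tau$ the total measure is therefore $O(\gamma^{1/D})$. Let $\gamma\to0$, and take the union of the resulting null sets over integers $R$ and $d$.
\end{proof}

\section{Normal Form and Commuting Operators}\label{sec:nf}

From now on $\mu\in\mathcal M$ is fixed. Multiplying the unknowns by $\del$ and dividing $t$ by $\del$ turns \eqref{eq:swe} into the same system with $\del=1$ and $\eps=1/\mu$. As in \cite{DMS,CS} we symmetrize it by putting $1+h=(1+\eta/2)^2$. With $U$ now denoting $(\bu,\eta)$, this gives
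\begin{equation}\label{eq:sym}
\partial_tU=F(U):=LU+Q(U)U,\qquad
Q(U)(\bv,\zeta)=-\big(\nabla_\bu\bv+\tfrac\eta2\nabla\zeta,\ \bu\cdot\nabla\zeta+\tfrac\eta2\div\bv\big).
\end{equation}

\paragraph{Classes of operators}
Let $\Psi^\rho$ be the Fr\'echet space of pseudodifferential operators of order $\rho$ and type $(1,0)$. Let $\cO^\rho$ be the space of operators bounded from $H^{s+\rho}$ to $H^s$ for every real $s$. Define $A\Theta_j=(n+\frac12)\Theta_j$, and let $P_\sigma$ be the orthogonal projection onto the modes with a given $\sigma$. By Lemma~\ref{lem:calc} in the appendix, $A\in\Psi^1$ has the scalar principal symbol $|\xi|$, the $P_\sigma\in\Psi^0$ have principal symbols of rank one, and
\begin{equation}\label{eq:LA}
L+iA(P_+-P_-)\in\Psi^0 .
\end{equation}
The operators $P_\sigma BP_{\sigma'}$ are the blocks of $B$. Let $\Pb^\rho$ consist of the block-diagonal elements of $\Psi^\rho$, and put $\Pd^\rho=\Pb^\rho+\Psi^{\rho-1}$. Because of the rank-one property,
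\begin{equation}\label{eq:gain}
[\Pd^\rho,\Pd^{\rho'}]\subset\Psi^{\rho+\rho'-1}.
\end{equation}
The principal symbol of $Q(U)$ is a combination of the identity and the symbol of $L$. Hence $Q(U)$ and $DF(U)$ belong to $\Pd^1$, and for real $U$ their Hermitian parts belong to $\Psi^0$.

\medskip
\paragraph{Hamiltonian structure}
Let $q=(\curl\bu+\mu z)/(1+h)$ be the potential vorticity, and let $b=(1+\eta/2)^{-1}$. The Poisson operator of the system \cite{She} is
\[
J(U)(\bw,g)=-\big(q\bw^\perp+\nabla(bg),\ b\div\bw\big).
\]
It satisfies $J^*=-J$, $J(0)=L$ and $J(\cI U)=-\cI J(U)\cI$.

\begin{lemma}\label{lem:J}
We have $DJ[F]=DF\,J+J\,DF^*$. Moreover $JP_0\in\Psi^0$ and $P_0JP_0\in\Psi^{-1}$.
\end{lemma}

\begin{proof}
The identity is invariant under changes of variables, so we check it in the variables $(\bu,h)$, in which $b$ is replaced by $1$. There $F=J\nabla H$ with $H=\frac12\int\big((1+h)|\bu|^2+h^2\big)$. Thus $DF=JD^2H+\mathcal Z$, where $\mathcal ZV=-((1+h)Dq[V]\,\bu^\perp,0)$. The term $JD^2H$ contributes nothing to $DF\,J+J\,DF^*$. Since $(1+h)Dq[J(\bw,g)]=-\bw\cdot\nabla q$,
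\[
(\mathcal ZJ+J\mathcal Z^*)(\bw,g)=\big((\bw\cdot\nabla q)\bu^\perp-(\bw\cdot\bu^\perp)\nabla q,\ 0\big)=\big((\bu\cdot\nabla q)\bw^\perp,\ 0\big).
\]
This equals $DJ[F](\bw,g)$, because $Dq[F]=-\bu\cdot\nabla q$.

Next, $LP_0\in\Psi^0$ by \eqref{eq:LA}. For a large constant $c$, \eqref{eq:cubicop} then shows that $P_0-\Pi^*B\in\Psi^{-2}$ with $B=\Pi P_0(M+c)^{-1}\in\Psi^{-1}$. Both $J\Pi^*f=(-q\nabla f+\mu\nabla(bzf),0)$ and $\Pi J\Pi^*f=-\curl(q\nabla f)$ are first-order operators. The last two assertions follow.
\end{proof}

\paragraph{Formal series}
We write real smooth fields as $a=\sum a_j\Theta_j$, so that $a_{\bar\jmath}=\overline{a_j}$ and the $a_j$ decrease rapidly. For $\bj=(j_1,\dots,j_d)$ put $a^\bj=a_{j_1}\cdots a_{j_d}$ and $\br\bj=\max\br{j_i}$, with $\br\bj=1$ if $d=0$. For a Fr\'echet space $\mathcal F$, let $\cP(\mathcal F)$ be the set of formal series
\[
f=\sum_{d\ge0}f_d,\qquad f_d=\sum_{\bj\in\JJ^d}f_\bj\,a^\bj,
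\]
with symmetric coefficients, such that for each $d$ every seminorm of $f_\bj$ is bounded by a polynomial in $\br\bj$. Each seminorm of $f_d(a)$ is then at most $C\|a\|_S^d$ for some $S$. Adjoints of operator series are taken for real $a$.

An operator series $B$ has entries $B_\bj(j,j')=\ip{B_\bj\Theta_{j'}}{\Theta_j}$. We call it \emph{regular} if for every degree and every $l$ there is a $C$ such that
\[
|B_\bj(j,j')|\le C\max(\br j,\br{j'})^{-l}\,\big(\br\bj\min(\br j,\br{j'})\big)^C .
\]
A series of fields $f$ is called regular if $Df$ is. The regular operator series form an algebra closed under adjoints. It contains every $\cP(\cO^\rho)$, and $\cP(\Psi^{-\infty})$ is an ideal in it. Regularity is also preserved by substituting, or differentiating along, a series in $\cP(C^\infty)$ without constant term. In each case the sums over intermediate indices converge by rapid decay. Directly from the definition,
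\begin{equation}\label{eq:smooth}
\text{a regular series supported where $\min(\br j,\br{j'})\le\br\bj$ lies in $\cP(\Psi^{-\infty})$.}
\end{equation}

Let $[j]\in\mathbb Z^{\JJ_+}$ be the $j$th unit vector if $j\in\JJ_+$. Put $[\bar\jmath]=-[j]$, so that $[j]=0$ on $\JJ_0$, and let $[\bj]=\sum[j_i]$. The \emph{weight} of a term $a^\bj\Theta_j$ is $[\bj]-[j]$, and the weight of an entry $B_\bj(j,j')$ is $[\bj]-[j]+[j']$. Monomials with $[\bj]=0$ are products of the $|a_j|^2$ and the zonal coordinates $a_j$, $j\in\JJ_0$. They are invariant under $O(2)$.

\begin{lemma}\label{lem:pd}
There are real regular series $\cU(a)=a+\cdots$ and $\cN(a)=La+\cdots$ such that
\begin{equation}\label{eq:pd}
D\cU\,\cN=F(\cU),\qquad\cN=-i\sum_j\Omega_j(a)\,a_j\Theta_j .
\end{equation}
The $\Omega_j=\omega_j+\cdots$ are real, contain only monomials with $[\bj]=0$, and satisfy $\Omega_{\bar\jmath}=-\Omega_j$. The series $\cU$ is $O(2)$-equivariant.
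\end{lemma}

\begin{proof}
In degree $d$ the first equation says that $D\cU_d\,La-L\cU_d+\cN_d$ equals a regular expression in the terms of lower degree. The operator acting on $\cU_d$ multiplies a term of weight $k$ by $-ik\cdot\omega$. Assign the terms of weight zero to $\cN_d$, and divide the others by $-ik\cdot\omega$ to obtain $\cU_d$. By \eqref{eq:dioph} the division costs only a fixed power of the largest index, so it preserves regularity.

This solution is the only one for which $\cN$ has weight zero and $\cU-a$ has no terms of weight zero. Therefore it is real, $\cU$ is equivariant, and $\cN(\cI a)=-\cI\cN(a)$. Recall that $(\cI a)_j=\overline{a_j}$. For $j\in\JJ_0$ the component $\cN_j$ contains only invariant monomials, so it is both even and odd under $\cI$, and vanishes; we put $\Omega_j=0$. For $j\notin\JJ_0$, a term $a^\bj\Theta_j$ of weight zero is $a_j\Theta_j$ times an invariant monomial. This defines $\Omega_j$, and the symmetry under $\cI$ makes it real.
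\end{proof}

Let $\dN$ and $\partial_L$ denote differentiation along $\cN$ and along $La$. They preserve each $\cP(\mathcal F)$ and annihilate the monomials with $[\bj]=0$. Define the diagonal series $\hat L\Theta_j=-i\Omega_j\Theta_j$, and put
\[
\cH B=\partial_LB-[L,B].
\]
The operator $\cH$ commutes with taking adjoints, and multiplies an entry of weight $k$ by $-ik\cdot\omega$. In the same way,
\begin{equation}\label{eq:w0}
\dN B=[\hat L,B]\qquad\text{if $B$ has weight zero.}
\end{equation}

\paragraph{Secular terms}
The series $\mathcal K=D\cN-\hat L$ is given by $\mathcal KV=-i\sum_j(D\Omega_j\,V)\,a_j\Theta_j$. It has weight zero, and it lies in $\cP(\Psi^{-\infty})$ by \eqref{eq:smooth}. The differentials of the $|a_j|^2$ and of the zonal coordinates vanish on its range, so $\mathcal K^2=0$. Define
\[
W=D\cU,\qquad\sK=W\mathcal KW^{-1}\in\cP(\Psi^{-\infty}),\qquad\cL=DF(\cU)-\sK,\qquad\cD=\dN-\cL .
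\]
Differentiating \eqref{eq:pd} gives $\dN W+W\,D\cN=DF(\cU)\,W$. Together with \eqref{eq:w0} this yields
\begin{equation}\label{eq:W}
\cD=W(\dN-\hat L)W^{-1},\qquad[\cD,\sK]=0,\qquad\sK^2=0 .
\end{equation}
Thus $W$ diagonalizes $\cD$. It cannot be used directly in energy estimates, because its terms may lose more and more derivatives. The next two lemmas extract from it a factor that can be used.

\medskip
\paragraph{Averaging}
For a regular series $B$, let $\Av B$ be obtained by deleting the monomials with $[\bj]\ne0$, the off-diagonal blocks, and the entries with $n\ne n'$ in the two diagonal blocks with $\sigma\ne0$. The last operation is averaging $e^{itA}Be^{-itA}$ over $t\in[0,2\pi]$. So $\Av$ preserves $\cP(\Psi^\rho)$ by Egorov's theorem. It commutes with $\cH$, with adjoints and with the action of $O(2)$. Series with $\Av B=B$ will be called averaged. They form an algebra that contains $\hat L$ and is annihilated by $\dN$.

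\begin{lemma}\label{lem:hom}
Let $G$ be regular and homogeneous, with $\Av G=0$ and $\cH G\in\cP(\Psi^\rho)$. Then $G\in\cP(\Psi^\rho)$, and its off-diagonal blocks belong to $\cP(\Psi^{\rho-1})$.
\end{lemma}

\begin{proof}
Let $B$ be the $(\sigma,\sigma')$ block of the coefficient of $a^\bj$ in $\cH G$. Put $\nu=[\bj]\cdot\omega$ and $B(t)=e^{it\sigma A}Be^{-it\sigma A}$. Define
\[
G'=\begin{cases}
BA^{-1}/(i(\sigma-\sigma'))&\text{if }\sigma\ne\sigma',\\[3pt]
(e^{-2\pi i\nu}-1)^{-1}\int_0^{2\pi}e^{-i\nu t}B(t)\,dt&\text{if }\sigma=\sigma',\ [\bj]\ne0,\\[3pt]
\frac1{2\pi}\int_0^{2\pi}(t-\pi)B(t)\,dt&\text{if }\sigma=\sigma',\ [\bj]=0 .
\end{cases}
\]
In the last case $B(t)$ has mean zero, because $\Av\cH G=0$. In the last two cases integration by parts gives $-i\nu G'+i\sigma[A,G']=B$. So by \eqref{eq:LA} and \eqref{eq:gain}, in all cases
\[
-i\nu G'-[L,G']-B\in\Psi^{\rho-1}.
\]
Also $G'\in\Psi^\rho$, and $G'\in\Psi^{\rho-1}$ in the first case. All seminorms are polynomial in $\br\bj$ by \eqref{eq:dioph}, and the series formed from the $G'$ has zero average.

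Iterating, we obtain for each $l$ a series $G^{(l)}$ in the asserted class such that $G''=G-G^{(l)}$ satisfies $\Av G''=0$ and $\cH G''\in\cP(\Psi^{-2l})$. By \eqref{eq:dioph}, the entries of $G''$ of nonzero weight are at most $C\br\bj^C(\br j\br{j'})^{\tau-l}$, with $\tau$ independent of $l$. Its entries of weight zero with $[\bj]=0$ have $j=j'$ or $j,j'\in\JJ_0$, so they vanish because $\Av G''=0$. For an entry of weight zero with $[\bj]\ne0$, one of $j,j'$ or their conjugates occurs in $\bj$, so these entries form a smoothing series by \eqref{eq:smooth}. The kernel of $G''_\bj$ therefore has as many derivatives as we wish when $l$ is large, with bounds polynomial in $\br\bj$. The kernel criterion in the appendix completes the proof.
\end{proof}

Let $\mathfrak g$ be the set of $G\in\cP(\Pb^1)$ with $G+G^*\in\cP(\Psi^0)$. By \eqref{eq:gain} it is a Lie algebra, and for $G\in\mathfrak g$
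\begin{equation}\label{eq:actions}
B\mapsto[G,B],\qquad B\mapsto G^*B+BG,\qquad B\mapsto GB+BG^*\qquad\text{preserve }\cP(\Pb^\rho).
\end{equation}

\begin{lemma}\label{lem:factor}
There is a series $\Phi=\cdots e^{G_2}e^{G_1}T$, with $T\in I+\cP(\Psi^{-1})$, $T_0=I$, and $G_d\in\mathfrak g$ homogeneous of degree $d$, such that $X=\Phi W$ is averaged and commutes with $O(2)$. Moreover
\[
\Phi\cD\Phi^{-1}=\dN-\cB,\qquad\text{where}\quad\cB=X\hat LX^{-1}\in\mathfrak g .
\]
\end{lemma}

\begin{proof}
For any regular $\Phi$ with constant term $I$, define $X=\Phi W$, and define $\cB$ by $\Phi\cD\Phi^{-1}=\dN-\cB$. By \eqref{eq:W},
\begin{equation}\label{eq:B}
\cB\Phi=\dN\Phi+\Phi\cL,\qquad\cB=(\dN X+X\hat L)X^{-1}.
\end{equation}

First take $\Phi=T=I+\sum_{d\ge1}T_d$, where $-T_d$ is the off-diagonal part of $W_d+\sum_{0<i<d}T_iW_{d-i}$. Then $T$ is regular and $X$ is block diagonal, and hence so is $\cB$. Suppose that $T_i\in\cP(\Psi^{-1})$ and $\cB_i\in\mathfrak g$ for $0<i<d$. In degree $d$ the first equation of \eqref{eq:B} gives
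\[
\cH T_d-\cB_d+\cL_d\in\cP(\Psi^0).
\]
The diagonal blocks of this relation show that $\cB_d\in\mathfrak g$. Since $\cL_d\in\cP(\Pd^1)$, the off-diagonal blocks show that $\cH T_d\in\cP(\Psi^0)$. So $T_d\in\cP(\Psi^{-1})$ by Lemma~\ref{lem:hom}.

Next suppose that $X$ is block diagonal and averaged in all degrees below $d$, and that $\cB\in\mathfrak g$. The second equation of \eqref{eq:B} shows that $\cB_d-\cH X_d$ is averaged. Hence $G_d=\Av X_d-X_d$ satisfies $\cH G_d=\Av\cB_d-\cB_d$. Applying Lemma~\ref{lem:hom} to $G_d$ and to $G_d+G_d^*$ gives $G_d\in\mathfrak g$. Replacing $\Phi$ by $e^{G_d}\Phi$ makes $X$ averaged through degree $d$, and replaces $\cB$ by
\[
e^{\ad G_d}\cB+\sum_{i\ge0}\frac{(\ad G_d)^i}{(i+1)!}\,\dN G_d\in\mathfrak g .
\]
The process converges degree by degree. Every step is equivariant, and an equivariant averaged series commutes with $O(2)$. Finally $\dN X=0$, so \eqref{eq:B} gives $\cB=X\hat LX^{-1}$.
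\end{proof}

\paragraph{Commuting operators}
We can now construct a conserved energy of order two, a modified rotation that commutes with $\cD$, and an elliptic operator whose commutator with $\cD$ is controlled by that rotation.

\begin{lemma}\label{lem:comm}
There are $\sR,\sA\in\cP(\Pd^1)$, with constant terms $\partial_\phi$ and $A$, and $\sC,\sC'\in\cP(\Psi^0)$, such that
\begin{equation}\label{eq:comm}
[\cD,\sR]=0,\qquad[\sR,\sA]=0,\qquad[\cD,\sA]=\sC\sR+\sC' .
\end{equation}
For every $r$ there is a Hermitian $\sE\in\cP(\Pd^2)+\cP(\cO^1)$, with constant term $\sE_0\ge cA^2$ for some $c>0$, such that
\begin{equation}\label{eq:E}
\dN\sE+\sE\cL+\cL^*\sE=0\qquad\text{through degree }r .
\end{equation}
\end{lemma}

\begin{proof}
In the blocks with $\sigma\ne0$, the series $X$ commutes with both $A$ and $\partial_\phi$, so it is diagonal. Hence $\cB=\hat L$ in those blocks. The remaining block $\cB^0=P_0\cB$ commutes with rotations, anticommutes with $\cI$, and vanishes on sector $0$. The series $[A,\cB]=[A,\cB^0]\in\cP(\Pb^1)$ has the same symmetries. By Lemma~\ref{lem:div} it equals $C\partial_\phi+C'$ with $C,C'\in\cP(\Pb^0)$. Define $\sR,\sA,\sC,\sC'$ by applying $B\mapsto\Phi^{-1}B\Phi$ to $\partial_\phi,A,C,C'$. They lie in the stated classes by \eqref{eq:actions}, and they satisfy \eqref{eq:comm} by Lemma~\ref{lem:factor}.

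To construct $\sE$, let $\sJ$ be the Taylor series of $J(\cU)$, and put $\hat J=W^{-1}\sJ(W^*)^{-1}$. By Lemma~\ref{lem:J},
\[
\dN\hat J-D\cN\,\hat J-\hat J\,D\cN^*=0 .
\]
The left side preserves weights, and its part of lowest degree is $\cH$, which is injective on entries of nonzero weight. By induction on the degree, $\hat J$ has weight zero. So $[\hat L,\Av\hat J]=0$ by \eqref{eq:w0}. Since $\hat L^*=-\hat L$, the anti-Hermitian series
\[
\tilde J=P_0\Av(\Phi\sJ\Phi^*)P_0=XP_0(\Av\hat J)P_0X^*
\]
satisfies
\begin{equation}\label{eq:BJ}
\cB^0\tilde J+\tilde J(\cB^0)^*=0 .
\end{equation}
Lemma~\ref{lem:J} and $T-I\in\cP(\Psi^{-1})$ show that $P_0T\sJ T^*P_0\in\cP(\Psi^{-1})$. By \eqref{eq:actions}, therefore, $\tilde J\in\cP(\Pb^{-1})$. Its constant term is $LP_0$. It commutes with rotations and anticommutes with $\cI$. As $\cI$ is the identity on sector $0$ of the range of $P_0$, the series $\tilde J$ vanishes there.

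We now divide $\tilde J$ by $\partial_\phi$ on the range of $P_0$. Let $E^0_0$ be the diagonal operator with entries $(\Lambda_j-\omega_j^2)/\mu$, except that the finitely many entries that are not positive are replaced by $1$. By \eqref{eq:west} those entries have $m=0$. Thus $E_0^0\in\Pb^2$ is bounded below by $cA^2$ on that range, and $LP_0=\partial_\phi(E_0^0)^{-1}$. Apply Lemma~\ref{lem:div} to the terms of positive degree to write
\[
\tilde J-LP_0=C_1\partial_\phi+C_2,\qquad C_1\in\cP(\Pb^{-2}),\quad C_2\in\cP(\Pb^{-r-3}).
\]
Taking anti-Hermitian parts, we may assume $C_1^*=C_1$ and $C_2^*=-C_2$. The series $C_2$ vanishes on sector $0$. Let $\partial_\phi^{-1}\in\cO^0$ be zero on that sector and $1/(im)$ on sector $m\neq0$. Then
\[
Y=(E_0^0)^{-1}+C_1+C_2\partial_\phi^{-1}
\]
is Hermitian and averaged, commutes with rotations, and satisfies $\partial_\phi Y=\tilde J$. Hence $\cB^0Y+Y(\cB^0)^*=0$. This follows from \eqref{eq:BJ} on the sectors $m\ne0$, and it is trivial on sector $0$. The Neumann series shows that the inverse $E^0$ of $Y$ lies in $\cP(\Pb^2)+\cP(\cO^{1-r})$.

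The averaged series $E=A^2(P_++P_-)+E^0P_0$ thus satisfies $E\cB+\cB^*E=0$. By \eqref{eq:B}, $\Phi^*E\Phi$ satisfies \eqref{eq:E} in all degrees. Let $\sE$ be its truncation at degree $r$. By \eqref{eq:actions}, the part of $E$ in $\cP(\Pb^2)$ yields a series in $\cP(\Pd^2)$. The other part is multiplied by at most $r$ factors of order one, so it yields a series in $\cP(\cO^1)$.
\end{proof}

\section{Uniform Bound and Convergence}\label{sec:unif}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:conv}]
We work with the rescaled symmetric system \eqref{eq:sym}, whose initial data satisfy $\|U_0\|_S\le C\del$. Increasing $s$, we may assume that it is even and at least the $s_*$ of Lemma~\ref{lem:nonlin}. Put
\[
t_*=\del^{-N-1},\qquad r=(6s+2)(N+1).
\]
By the local theory of symmetric hyperbolic systems \cite[\S16.1]{Ta3}, the solution remains in $H^S$ as long as its $C^1$ norm is bounded. So it suffices to prove a priori estimates on $[0,t_*]$; negative times follow by reversibility. By approximation we may assume $U_0\in C^\infty$, since all constants will depend on $U_0$ only through $K$.

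\medskip
\noindent\emph{The approximate solution.}
Let $a(0)$ be the value at $U_0$ of the formal inverse of $\cU$, truncated at degree $r$. Let $\Omega_j$ now denote the value at $a(0)$ of the series $\Omega_j$ truncated at degree $r$, and put
\[
a_j(t)=e^{-i\Omega_jt}a_j(0).
\]
The moduli $|a_j|$ and the zonal coordinates are constant in time, so the Sobolev norms of $a(t)$ are bounded by multiples of their initial values. For a formal series $f$, let $f(t)$ be its truncation at degree $r$, evaluated at $a(t)$.

Only finitely many series and seminorms occur below. We choose $S$ so large that, in those seminorms, every term of degree $d$ is $O(\del^d)$ uniformly in $t$. Then $\frac d{dt}f(t)=(\dN f)(t)+O(\del^{r+1})$. Each formal identity holds for the truncations up to finitely many terms of degree greater than $r$, and each such term is $O(\del^{r+1})$ in the space to which it belongs.

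Let $\cD_t=\partial_t-\cL(t)$. From now on $\sK,\sR,\sA,\sC,\sC',\sE$ denote the truncations evaluated at $a(t)$. It is essential that, by \eqref{eq:gain}, the errors do not have higher order than the operators themselves. Namely, with $\cD_t$ in place of $\cD$, the identities \eqref{eq:comm} hold up to $O(\del^{r+1})$ in $\cO^1$, and \eqref{eq:E} holds up to $O(\del^{r+1})$ in $\cO^2$. The operators $[\cD_t,\sK]$ and $\sK^2$ are smoothing and of size $O(\del^{r+1})$.

By \eqref{eq:pd}, the error $V=U-\cU(t)$ satisfies
\[
\cD_tV=\sK V+Q(V)V+f,\qquad\|f\|_s+\|V(0)\|_s\le C\del^{r+1}.
\]
To remove the secular term, put $\tilde V=V-t\sK V$. Since $V=(I+t\sK)\tilde V+t^2\sK^2V$ and $t_*^2\del^{r+1}\le\del$, each of $\|V\|_s$ and $\|\tilde V\|_s$ is at most $Ct_*$ times the other. Moreover
\[
\cD_t\tilde V=(I-t\sK)(Q(V)V+f)-t(\sK^2+[\cD_t,\sK])V .
\]
Because $\sK$ is smoothing, as long as $\|V\|_s\le1$ this has the form
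\begin{equation}\label{eq:Vt}
\cD_t\tilde V=Q(V)\tilde V+g,\qquad\|g\|_s\le Ct_*(\|V\|_s^2+\del^{r+1}).
\end{equation}

\medskip
\noindent\emph{The energy estimate.}
Define $y\ge0$ by
\[
y^2=\sum_{i+l\le s-1}t_*^{-2i}\ip{\sE\,\sA^i\sR^l\tilde V}{\sA^i\sR^l\tilde V}.
\]
The weights allow derivatives across the zonal direction to grow linearly in time, as they do in a shear flow. Since $\sA=A+O(\del)$ in $\cO^1$ and $\sE=\sE_0+O(\del)$ in $\cO^2$, for small $\del$ the quantity $y$ is uniformly equivalent to $\sum t_*^{-i}\|\sR^l\tilde V\|_{i+1}$. In particular,
\begin{equation}\label{eq:equiv}
y\le C\|\tilde V\|_s,\qquad\|\tilde V\|_s\le Ct_*^{s-1}y,\qquad\|V\|_s\le Ct_*^sy .
\end{equation}

Expand $[\cD_t,\sA^i\sR^l]$ using \eqref{eq:comm}, and move the additional factor $\sR$ to the right through the powers of $\sA$. This gives
\[
\|[\cD_t,\sA^i\sR^l]\tilde V\|_1\le C\big(\|\sR^{l+1}\tilde V\|_i+\|\sR^l\tilde V\|_i\big)+C\del^{r+1}\|\tilde V\|_s ,
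\]
where the first term on the right is absent if $i=0$. For $i\geq1$ the pairs $(i-1,l+1)$ and $(i-1,l)$ occur in the sum defining $y$. Hence
\[
t_*^{-i}\|[\cD_t,\sA^i\sR^l]\tilde V\|_1\le Ct_*^{-1}y+C\del^{r+1}\|\tilde V\|_s .
\]
By \eqref{eq:E}, for any smooth $V'$,
\[
\tfrac d{dt}\ip{\sE V'}{V'}=2\operatorname{Re}\ip{\sE\cD_tV'}{V'}+O(\del^{r+1})\|V'\|_1^2 .
\]
Apply this with $V'=\sA^i\sR^l\tilde V$ and use \eqref{eq:Vt}. The term $Q(V)\tilde V$ contributes at most $C\|V\|_s\|\tilde V\|_s^2$, by Lemma~\ref{lem:nonlin} applied to the Hermitian operator $(\sA^i\sR^l)^*\sE\,\sA^i\sR^l$. We obtain
\[
\tfrac d{dt}y^2\le Ct_*^{-1}y^2+Ct_*\|\tilde V\|_s(\|V\|_s^2+\del^{r+1}).
\]
By \eqref{eq:equiv}, therefore,
\[
y'\le Ct_*^{-1}y+Ct_*^{3s}(y^2+\del^{r+1}),\qquad y(0)\le C\del^{r+1}.
\]

As long as $y\le t_*^{-3s-1}$, which for small $\del$ implies $\|V\|_s\le1$, Gronwall's inequality on $[0,t_*]$ gives
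\[
y\le Ct_*^{3s+1}\del^{r+1}=C\del\,t_*^{-3s-1}.
\]
For small $\del$ this is less than the assumed bound, which therefore holds on all of $[0,t_*]$. Thus $\|V\|_s\le C\del^2$ there. Undoing the scaling proves Theorem~\ref{thm:main}.

\medskip
\noindent\emph{The asymptotic form.}
In $H^s$ we have $\cU(t)=a(t)+O(\del^2)$, $a(0)=U_0+O(\del^2)$ and $h=\eta+O(\del^2)$. In the original variables this is \eqref{eq:asym}.

By the proof of Lemma~\ref{lem:pd}, the linear term of the series $\Omega_j$ is $i\ip{D^2F[\mathbb Pa,\Theta_j]}{\Theta_j}$. The change of variables from $h$ to $\eta$ alters the quadratic part of the equation only by terms of nonzero weight, so $D^2F[\mathbb Pa,\cdot\,]$ may be replaced here by $\mathcal Q'(\mathbb Pa)$. Hence $\Gamma_j$ is real, and
\[
|\Omega_j-\omega_j-\del\Gamma_j|\le C\del^2\br j^{C'}
\]
for some exponent $C'$ independent of $K$. The operators $e^{-tL/\del}$ are diagonal in the basis $\Theta_j$, so they are uniformly bounded on $H^s$. Taking $S\ge s+C'$, we obtain \eqref{eq:profile} from \eqref{eq:asym}.
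\end{proof}

\appendix
\section{Pseudodifferential Operators on the Sphere}

We use the standard calculus on a compact manifold \cite{Ta}, in which all operations are continuous in the Fr\'echet topologies. It includes the following two facts. The square root of a positive elliptic operator of order two with scalar principal symbol belongs to $\Psi^1$. If $A'\in\Psi^1$ is self-adjoint with principal symbol $|\xi|$, then $B\mapsto e^{itA'}Be^{-itA'}$ is continuous on $\Psi^\rho$, uniformly for bounded $t$ (Egorov's theorem).

We also use a \emph{kernel criterion}. Each seminorm of $\Psi^\rho$ is bounded by the $C^l$ norm of the Schwartz kernel, for some $l$. So if for every $l$ an operator is the sum of an element of $\Psi^\rho$ and an operator with a $C^l$ kernel, then it lies in $\Psi^\rho$, with corresponding bounds. Elements of $\cO^{-l-3}$ have $C^l$ kernels.

\begin{lemma}\label{lem:calc}
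The operator $A$ belongs to $\Psi^1$ and has principal symbol $|\xi|$. The operator $P_\sigma$ belongs to $\Psi^0$, and its principal symbol is the rank-one eigenprojection of the principal symbol of $iL$ for the eigenvalue $\sigma|\xi|$.
\end{lemma}

\begin{proof}
The first part is the argument of \cite{CdV}. Let $A_\circ=(\frac14-\Delta)^{1/2}$ and $D=(M+c)^{1/2}$, with $c$ large. Then $D-A_\circ\in\Psi^{-1}$ and $e^{2\pi iA_\circ}=-I$. By Lemma~\ref{lem:spec}(a), the eigenvalues of $D-A$ are $O(1/n)$. In particular, $\|U\|_s$ is equivalent to $\|A^sU\|_0$, and a diagonal operator with entries $O(n^{-l})$ lies in $\cO^{-l}$.

Expand $e^{itD}$ about $e^{itA_\circ}$ by Duhamel's formula. By Egorov's theorem the $l$th term at $t=\pm2\pi$ lies in $\Psi^{-l}$, and the remainder after it lies in $\cO^{-l-1}$. So $\sin2\pi D\in\Psi^{-1}$ by the kernel criterion. Up to a smoothing operator of finite rank, $2\pi(D-A)=-\arcsin(\sin2\pi D)$. Taylor's formula and the kernel criterion give $D-A\in\Psi^{-1}$.

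The operator $H=iLD^{-1}\in\Psi^0$ has eigenvalues $\sigma+O(1/n)$. Its principal symbol has the simple eigenvalues $0,\pm1$, so $H^3-H\in\Psi^{-1}$. Let $f_l$ be a polynomial equal to $1+O((x-\sigma)^l)$ at $\sigma$ and vanishing to order $l$ at the other two of these points. Then $P_\sigma-f_l(H)\in\cO^{-l}$. Also $f_l(H)-f_1(H)\in\Psi^{-1}$, since $x^3-x$ divides $f_l-f_1$. By the kernel criterion, $P_\sigma-f_1(H)\in\Psi^{-1}$.
\end{proof}

\begin{lemma}\label{lem:div}
Suppose that $B\in P_0\Psi^\rho P_0$ commutes with rotations and anticommutes with $\cI$. For every $l\ge1$ we can write $B=C\partial_\phi+C'$, where $C\in P_0\Psi^{\rho-1}P_0$ commutes with $O(2)$ and $C'\in P_0\Psi^{\rho-l}P_0$. Both $C$ and $C'$ depend linearly and continuously on $B$.
\end{lemma}

\begin{proof}
Modulo lower order, the symbol of $B$ is a scalar $b(x,\xi)$, namely its trace, times the symbol of $P_0$. After averaging over $O(2)$ with the appropriate sign, $b$ is invariant under rotations and odd under reflections in meridian planes. The symbol of $\partial_\phi$ is $i\xi_\phi$, where $\xi_\phi$ is the vertical component of $x\times\xi$. Every $(x,\xi)$ with $\xi_\phi=0$ is fixed by one of those reflections, so $b$ vanishes there.

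Zero is a regular value of $\xi_\phi$ on the unit cosphere bundle. Hence $b/(i\xi_\phi)$, cut off near $\xi=0$, is a symbol of order $\rho-1$. Quantize it, multiply by $P_0$ on both sides, and average over $O(2)$ to obtain $C$. Then $B-C\partial_\phi$ satisfies the hypotheses with $\rho-1$ in place of $\rho$, and we iterate.
\end{proof}

\begin{lemma}\label{lem:nonlin}
There is an $s_*\ge4$ such that for even $s\ge s_*$, real $f$, and Hermitian $B=B_1+B_2$ with $B_1\in\Pd^{2s}$ and $B_2\in\cO^{2s-1}$,
\[
|\operatorname{Re}\ip{BQ(f)V}V|\le C\|f\|_s\|V\|_s^2 ,
\]
where $C$ depends on finitely many seminorms of $B_1$ and $B_2$.
\end{lemma}

\begin{proof}
We may assume that $B_1$ and $B_2$ are Hermitian. The term with $B_2$ is at most $C\|Q(f)V\|_{s-1}\|V\|_s$, which satisfies the bound. Write $B_1=D_sB_0D_s$, with $D_s=(1-\Delta)^{s/2}$ and $B_0\in\Pd^0$. The usual product estimates give $\|[D_s,Q(f)]V\|_0\le C\|f\|_s\|V\|_s$. It remains to bound $B_0Q(f)+Q(f)^*B_0$ on $L^2$. By \eqref{eq:gain}, this operator is a continuous bilinear function of $(B_0,f)\in\Pd^0\times C^\infty$ with values in $\Psi^0$. Its norm on $L^2$ is therefore at most a seminorm of $B_0$ times $\|f\|_{s_*}$, for some $s_*$ that does not depend on $s$ or $B$.
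\end{proof}

\end{document}
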